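\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{fact}{Fact}[section]
\newtheorem{conjecture}{Conjecture}
\newcommand{\F}{\mathbb F}
\newcommand{\Cc}{\mathscr C}
\newcommand{\Ss}{\mathcal S}
\newcommand{\Tt}{\mathcal T}
\newcommand{\Xx}{\mathcal X}
\newcommand{\Yy}{\mathcal Y}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\rk}{rank}

\title{Pivoting to grids in matrix classes with unbounded rank-width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Symmetric, skew-symmetric and Hermitian matrices over finite fields encode graphs, directed and edge-colored graphs, and representable matroids. We prove that a class of such matrices over a fixed finite field has bounded rank-width if and only if its pivot-minors omit the fundamental matrix of some planar graph. This is a grid theorem for the cliquewidth of arbitrary binary structures, and for delta-matroids representable over finite fields. Its special cases include the grid theorems for representable matroids and for vertex-minors, as well as Oum's conjecture on pivot-minors of graphs.

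The proof rests on a connectivity statement. If a planar fundamental matrix is excluded, then among sufficiently many vertices, many can be turned into twins by deleting other vertices, while a prescribed connectivity drops only by a constant.
\end{abstract}

\section{Introduction}

\subsection{Background and the main result}

\paragraph{Obstructions to bounded width}
Ossona de Mendez, Pilipczuk and Siebertz~\cite{OPS} proved that a graph class has bounded shrubdepth exactly when it does not transduce all paths in first-order logic. They presented this as the first of three obstruction statements, the other two relating linear cliquewidth to trees and cliquewidth to grids. Each of them calls for a description of unavoidable substructures. For shrubdepth, the unavoidable pivot-minors were found by Ahn, Hendrey, Kwon and Oum~\cite{AHKO}. For linear cliquewidth, see Boja\'nczyk and Ohlmann~\cite{BO} and Choi and Oum~\cite{CO26}. For cliquewidth one needs a grid theorem; for instance, Courcelle and Oum~\cite{CO} transduce grids with modular counting by appealing to the grid theorem for binary matroids.

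Cliquewidth is defined for all structures with binary relations. Our aim is a single grid theorem that covers all of them, together with the matroids representable over finite fields.

\paragraph{Matrices and pivot-minors}
Fix a field $\F$ with $q$ elements and characteristic $p$, an automorphism $a\mapsto\bar a$ of order at most two, and a sign $\varepsilon\in\{1,-1\}$. For a matrix or scalar $A$, let $A^\dagger$ be its conjugate transpose and let $A^*=\varepsilon A^\dagger$. We call $A$ \emph{self-adjoint} if $A^*=A$. Depending on the choices, this means symmetric, skew-symmetric, Hermitian or skew-Hermitian. The indices of $A$ are its \emph{vertices}.

The \emph{cut-rank} of $X\subseteq V=V(A)$ is $\rho_A(X)=\rk A[X,V\setminus X]$. The \emph{rank-width} of $A$ is the least $w$ for which $V$ is the leaf set of a subcubic tree whose edges all define cuts of cut-rank at most $w$.

A set $P\subseteq V$ is \emph{nonsingular} if the principal submatrix $A[P]$ is nonsingular. With $U=V\setminus P$, the \emph{pivot} on $P$ is the self-adjoint matrix
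\[
A*P=\begin{pmatrix}
-\varepsilon A[P]^{-1}&\varepsilon A[P]^{-1}A[P,U]\\
A[U,P]A[P]^{-1}&A[U]-A[U,P]A[P]^{-1}A[P,U]
\end{pmatrix}.
\]
\emph{Scaling} a vertex by $c\ne0$ multiplies its column by $c$ and its row by $\bar c$. A \emph{pivot-minor} of $A$ is obtained by pivots, scalings and vertex deletions, up to renaming the vertices. For adjacency matrices over $\mathrm{GF}(2)$, these are the usual rank-width and pivot-minors of graphs.

\paragraph{Grid theorems}
Let $H$ be an oriented graph and $T$ a maximal forest of $H$. Let $F$ be the $T\times(E(H)\setminus T)$ matrix that expresses the incidence vectors of the other edges in terms of those of $T$. We call
\[
\begin{pmatrix}0&F\\F^*&0\end{pmatrix}
\]
a \emph{fundamental matrix} of $H$. Its cut-rank function is the connectivity function of the cycle matroid of $H$. In particular, the fundamental matrices of grids have unbounded rank-width.

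Robertson and Seymour~\cite{RS5} proved the grid theorem for graph minors. Geelen, Gerards and Whittle~\cite{GGW} extended it to matroids representable over a finite field, and Geelen, Kwon, McCarty and Wollan~\cite{GKMW} proved a version for vertex-minors. Over $\mathrm{GF}(2)$, the fundamental matrices of planar graphs are the adjacency matrices of bipartite circle graphs~\cite{dF}. Oum proposed the following statement, which implies the binary matroid theorem and the vertex-minor theorem (see~\cite{GKMW}).

\begin{conjecture}[\cite{Oum09}]\label{conj:oum}
For every bipartite circle graph $H$, the graphs with no pivot-minor isomorphic to $H$ have bounded rank-width.
\end{conjecture}

The published cases are bipartite graphs, line graphs and circle graphs~\cite{GGW,Oum09}. Our main result treats every finite field and every type of self-adjoint matrix, with arbitrary diagonal entries.

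\begin{theorem}\label{thm:main}
For every fundamental matrix $A_0$ of a planar graph there is $w\in\mathbb N$, depending on $\F$ and $A_0$, such that every self-adjoint matrix over $\F$ of rank-width at least $w$ has $A_0$ as a pivot-minor.
\end{theorem}

Conjecture~\ref{conj:oum} is the case of $\mathrm{GF}(2)$ with zero diagonal. The theorem of~\cite{GGW} for representable matroids is the case of matrices with two zero diagonal blocks. The proof does not use any earlier grid theorem. We make no attempt to estimate $w$.

\subsection{Connectivity statements}

Call a class of self-adjoint matrices \emph{grid-free} if it is closed under pivot-minors and omits some fundamental matrix of a planar graph. For disjoint vertex sets $Q,R,Y$ of $A$, the connectivity between $Q$ and $R$ through $Y$ is
\[
\kappa_A(Q,R;Y)=\min_{X\subseteq Y}\rk A[Q\cup X,\ R\cup(Y\setminus X)].
\]
It is monotone in each of the three sets.

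Two sequences $(x_j)$ and $(y_j)$ of the same length are \emph{coupled} if all their terms are distinct and, for all $i\neq j$, the four entries of $A[\{x_i,x_j\},\{y_i,y_j\}]$ are not all equal. Matchings and half-graphs are examples. A \emph{family} is a sequence of tuples of vertices, all of the same length. Its \emph{layers} are the sequences obtained by fixing a position in the tuples. A family with at least two layers is \emph{connected} if the relation of being coupled defines a connected graph on its layers. Finally, a vertex $z$ \emph{distinguishes} $s$ and $s'$ if $A(z,s)\ne A(z,s')$.

Theorem~\ref{thm:main} is derived from the next two statements. In both, the loss $r$ does not depend on $k$.

\begin{theorem}\label{thm:family}
For every grid-free class $\Cc$ there is $r$ such that for all $k,\ell$ there is $M$ with the following property. If $A\in\Cc$, $\kappa_A(Q,R;Y)\ge k$, and $O_1,\dots,O_M$ is a connected family of $\ell$-tuples, then $\kappa_A(Q,R;Y\setminus O_t)\ge k-r$ for some $t$.
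\end{theorem}

\begin{theorem}\label{thm:twins}
For every grid-free class $\Cc$ there is $r$ such that for all $k,m$ there is $M$ with the following property. If $A\in\Cc$, $\kappa_A(Q,R;Y)\ge k$, and $s_1,\dots,s_M$ is a sequence of vertices outside $Y$, then there is a subsequence of length $m$ such that
\[
\kappa_A(Q\setminus D,R\setminus D;Y\setminus D)\ge k-r,
\]
where $D$ is the set of vertices that distinguish two terms of the subsequence.
\end{theorem}

To prove them, we show that after a pivot, a minimal set carrying the connectivity is described by a word over a bounded alphabet, as in the letter graphs of Petkov\v sek~\cite{Pet}. If a connected family meets many different letters, then we can construct a grid.

For Theorem~\ref{thm:main}, we join many pairs of terminals by short connections, one pair at a time. Theorem~\ref{thm:twins} protects each connection from later pivots, at a small cost to the pairs not yet joined. The resulting configuration violates Theorem~\ref{thm:family}.

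This plan borrows from earlier work. Fixing one connection while preserving a hierarchy of other linkages comes from Diestel, Gorbunov, Jensen and Thomassen~\cite{DGJT}. Building short links in a highly connected minor comes from~\cite{GGW,GKMW}. The disentangling lemma of~\cite{GKMW} fails for pivots, as its authors point out, and Theorem~\ref{thm:twins} takes its place. Our final configuration resembles the crossings of Dreier, M\"ahlmann and Toru\'nczyk~\cite{DMT}.

\subsection{Other corollaries}

Fix a finite signature of binary relations. Over $\F=\mathrm{GF}(p^2)$ with $p$ large, encode the atomic types of ordered pairs injectively by field elements, so that reversing a pair conjugates its code. Every structure then becomes a Hermitian matrix with zero diagonal. For directed graphs, $\mathrm{GF}(4)$ suffices. Kant\'e and Rao~\cite{KR} showed that a class of structures has bounded cliquewidth exactly when these matrices have bounded rank-width. Hence Theorem~\ref{thm:main} gives the following.

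\begin{corollary}
A class of binary structures has unbounded cliquewidth if and only if every fundamental matrix of a planar graph is a pivot-minor of the matrix of one of its members.
\end{corollary}

The nonsingular sets of a self-adjoint matrix form a delta-matroid, and pivots correspond to twists; see~\cite{Bou,Kan}. A fundamental matrix of $H$ represents a twist of the cycle matroid of $H$.

\begin{corollary}
For every planar graph $H$, every delta-matroid represented over $\F$ by a self-adjoint matrix of sufficiently large rank-width has a minor that is a twist of the cycle matroid of $H$.
\end{corollary}

Oum~\cite{Oum12} and Kant\'e~\cite{Kan} proved that self-adjoint matrices of bounded rank-width over a finite field are well-quasi-ordered by pivot-minors.

\begin{corollary}
Every grid-free class is well-quasi-ordered by pivot-minors.
\end{corollary}

The grid can also be placed in a prescribed tangle (tangles are defined in Section~\ref{sec:prelims}). Put $g(j)=(6^{j+1}-1)/5$.

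\begin{corollary}
Let $A_0$ be a fundamental matrix of a planar graph, and let $\Tt$ be a tangle of $A$ of sufficiently large order. Then $A$ has a copy of $A_0$ as a pivot-minor, on a vertex set $U$ such that $|U\cap X|\le g(\rho_A(X))$ for every $X\in\Tt$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:main} to the pivot-minor given by Lemma~\ref{lem:tangle}. That lemma gives the bound when $g(\rho_A(X))$ is less than the order of $\Tt$. Otherwise the bound is trivial, since we may assume that the order is at least $|U|$.
\end{proof}

\section{Preliminaries}\label{sec:prelims}

\paragraph{Pivots}
We write $[n]=\{1,\dots,n\}$, $X+v$ for $X\cup\{v\}$, and $e_v$ for a unit vector. \emph{Contracting} a nonsingular set $P$ means passing to the Schur complement $(A*P)-P$. A matrix of rank $c$ has at most $q^c$ distinct rows and at most $q^c$ distinct columns. Hence a large square matrix of bounded rank has a large constant principal submatrix.

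Following Bouchet~\cite{Bou}, we use the space $L(A)=\{(x,Ax):x\in\F^V\}$. The space $L(A*P)$ arises from $L(A)$ by replacing $(x_v,y_v)$ with $(y_v,-\varepsilon x_v)$ for each $v\in P$. Consequently, every pivot-minor of $A$ is a scaled principal submatrix of a single pivot $A*P$.

For $X\subseteq V$, let $L_X$ consist of the vectors of $L(A)$ supported on $X$, and put
\[
\beta_X\bigl((x,y),(x',y')\bigr)=\sum_{v\in X}(\bar x_vy'_v-\varepsilon\bar y_vx'_v).
\]
Substituting $y=Ax$ and $y'=Ax'$ shows that
\begin{equation}\label{eq:rank}
\rho_A(X)=|X|-\dim L_X=\tfrac12\rk\bigl(\beta_X\text{ on }L(A)\bigr).
\end{equation}
The function $\rho_A$ is symmetric and submodular. Both $\dim L_X$ and $\beta_X$ are preserved by pivots, and hence so is $\rho_A$. In particular, $\kappa_A(Q,R;Y)$ is preserved by pivots on subsets of $Q\cup R\cup Y$.

\begin{fact}\label{fact:seal}
If $s,s'\notin P$ and no vertex of $P$ distinguishes them, then the same vertices distinguish $s$ and $s'$ in $A$ and in $A*P$.
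\end{fact}
\begin{proof}
For $x=e_s-e_{s'}$, the vector $(x,Ax)$ vanishes on $P$, so it also belongs to $L(A*P)$.
\end{proof}

We also use three standard facts.

\begin{fact}\label{fact:basis}
If $P$ indexes a basis of the columns of a self-adjoint matrix, then $P$ is nonsingular and contracting it leaves a zero matrix.
\end{fact}

A \emph{path matrix} is a tridiagonal matrix whose entries next to the diagonal are all nonzero. The following comes from the three-term recurrence.

\begin{fact}\label{fact:path}
Let $N$ be a path matrix. If $N$ is singular, then its kernel is spanned by a vector with nonzero first and last coordinates, and deleting the first index makes $N$ nonsingular. If $N$ is nonsingular, then $N^{-1}e_1$ has a nonzero last coordinate.
\end{fact}

\begin{fact}\label{fact:minor}
If $H$ is a minor of $G$, then every fundamental matrix of $H$ is a pivot-minor of every fundamental matrix of $G$. Every planar graph is a minor of a grid. Thus a grid-free class contains no fundamental matrix of a graph with a sufficiently large grid minor.
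\end{fact}

\paragraph{Linking}
The next three lemmas adapt results of Oum~\cite{Oum05,Oum12} and of Geelen, Gerards, Robertson and Whittle~\cite{GGRW03}. We prove them in the form we need. If the column of $v$ is nonzero, then $v$ lies in a nonsingular set $P$ of size at most two; put $A/v=(A*P)-v$. Otherwise put $A/v=A-v$.

\begin{lemma}\label{lem:bixby}
For $X,Y\subseteq V-v$,
\[
\rho_{A-v}(X)+\rho_{A/v}(Y)\ge\rho_A(X\cap Y)+\rho_A(X\cup Y+v)-1.
\]
\end{lemma}
\begin{proof}
If the column of $v$ is zero, use submodularity. Otherwise, the vectors of $L(A-v)$ supported on $X$ correspond bijectively to $E_1=\{(x,y)\in L_{X+v}:x_v=0\}$. Those of $L(A/v)$ supported on $Y$ correspond bijectively to $E_2=\{(x,y)\in L_{Y+v}:y_v=0\}$. Since $E_1\cap E_2=L_{X\cap Y}$ and $E_1+E_2\subseteq L_{X\cup Y+v}$, the claim follows from~\eqref{eq:rank}.
\end{proof}

\begin{lemma}\label{lem:link}
If $\kappa_A(Q,R;Y)\ge k$, then $\rk(A*P)[Q,R]\ge k$ for some nonsingular $P\subseteq Q\cup R\cup Y$.
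\end{lemma}
\begin{proof}
Assume $V=Q\cup R\cup Y$. For $v\in Y$, Lemma~\ref{lem:bixby} shows that the connectivity is at least $k$ in one of $A-v$ and $A/v$. Apply induction.
\end{proof}

\paragraph{Tangles}
A \emph{tangle of order $\theta\ge2$} is a collection $\Tt$ of sets of cut-rank less than $\theta$ such that:
\begin{itemize}
\item whenever $\rho(X)<\theta$, one of $X$ and $V\setminus X$ belongs to $\Tt$;
\item no three members of $\Tt$ cover $V$; and
\item no member of $\Tt$ is the complement of a single vertex.
\end{itemize}
Such a tangle exists if and only if the rank-width is at least $\theta$~\cite{RS10,GGRW06}. Every set of fewer than $\theta$ vertices belongs to $\Tt$, by induction on its size. So the complement of a member has at least $\theta$ vertices.

\begin{lemma}\label{lem:tangle}
Let $\Tt$ be a tangle of order $\theta$ of $A$. Some pivot-minor $A'$ has a tangle $\Tt'$ of order $\theta$ that contains $X\cap V(A')$ for all $X\in\Tt$, and in which every member $X$ with $g(\rho_{A'}(X))<\theta$ has at most $g(\rho_{A'}(X))$ vertices.
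\end{lemma}
\begin{proof}
Choose $A',\Tt'$ with the first property and with fewest vertices, and rename them $A,\Tt$. Suppose that $X\in\Tt$ violates the second property, with $j=\rho(X)$ minimum. Put $\gamma=g(j-1)$, so that $g(j)=6\gamma+1$. Both $X$ and $V\setminus X$ have more than $6\gamma+1$ vertices, and every cut of rank less than $j$ has a side of size at most $\gamma$. Pick $v\in X$ and put $X'=X-v$.

For some $H\in\{A-v,A/v\}$, every cut of $H$ of rank less than $j$ has a side of size at most $2\gamma$. Otherwise take an offending cut in each matrix. We can name their sides $Y_1,Y_2$ so that both $Y_1\cap Y_2$ and $(V-v)\setminus(Y_1\cup Y_2)$ have more than $\gamma$ vertices. Lemma~\ref{lem:bixby} then gives $2j-2\ge2j-1$, which is absurd.

In particular $\rho_H(X')=j$. By~\eqref{eq:rank}, $L(A)$ and $L(H)$ have the same vectors supported on $V\setminus X$, up to the coordinate changes of the pivot. Hence subsets of $V\setminus X$ have the same cut-rank in $A$ and in $H$.

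Call $Y\subseteq V-v$ \emph{heavy} if $\rho_H(Y\cap X')\ge j$. This holds if $j=0$ or $|Y\cap X'|>2\gamma$. For heavy $Y$, submodularity gives $\rho_A(Y\cup X)=\rho_H(Y\cup X')\le\rho_H(Y)$. Let $\Tt_H$ consist of the sets $Y$ with $\rho_H(Y)<\theta$ for which $Y\setminus X$ or $Y\cup X$ is in $\Tt$. For a heavy $Y\in\Tt_H$ we have $Y\cup X\in\Tt$, as otherwise its complement, $Y\setminus X$ and $X$ would be members covering $V$.

Among any three sets covering $V-v$, one is heavy, and the complement of a single vertex is heavy. The three tangle axioms for $\Tt_H$ now follow from those for $\Tt$. Moreover, if $Y\in\Tt$ then $Y-v\in\Tt_H$. Otherwise the complement of $Y-v$ is in $\Tt_H$, and the member of $\Tt$ witnessing this covers $V$ together with $X$ and $Y$. This contradicts minimality.
\end{proof}

Call a matrix \emph{$\theta$-connected} if it has at least $\theta$ vertices and every cut of rank $j$ with $g(j)<\theta$ has a side of size at most $g(j)$. This property is preserved by pivots. By Lemma~\ref{lem:tangle}, a pivot-minor-closed class of unbounded rank-width contains $\theta$-connected matrices for every $\theta$.

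\section{Minimal linkages}\label{sec:linkage}

\begin{definition}
For $k\geq1$, a triple $(Q,R,W)$ is a \emph{minimal $k$-linkage} of $A$ if $\kappa_A(Q,R;W)\ge k$, and this fails when any one vertex is removed from $Q$, $R$ or $W$.
\end{definition}

Whenever $\kappa_A(Q,R;Y)\ge k$, the three sets contain a minimal $k$-linkage. Its structure comes from uncrossing minimum cuts, as in work on intertwining connectivities~\cite{CW}.

\begin{lemma}\label{lem:order}
Let $(Q,R,W)$ be a minimal $k$-linkage of $A$, and put $Z=Q\cup R$. Then $|Q|=|R|=k$. Moreover, there are a linear order on $W$ and a nonsingular set $P$ with $W\subseteq P\subseteq W\cup Z$ such that, in $A_1=A*P$, the matrix $A_1[Q,R]$ is nonsingular and
\begin{equation}\label{eq:letter}
A_1(v,v')=A_1[v,R]\,A_1[Q,R]^{-1}A_1[Q,v']\qquad\text{for all $v<v'$ in $W$.}
\end{equation}
\end{lemma}
\begin{proof}
Work in $A[W\cup Z]$. Deleting a vertex changes each cut-rank by at most one, so the connectivity equals $k$. Call $X\subseteq W$ \emph{tight} if $\rho(Q\cup X)=k$. By submodularity, tight sets are closed under unions and intersections.

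For each $v\in W$, minimality gives $X_v\subseteq W-v$ with $\rho_{A-v}(Q\cup X_v)=k-1$. So $X_v$ and $X_v+v$ are tight, and it follows that $\emptyset$ and $W$ are tight. If $X\subsetneq X'$ are tight and $v\in X'\setminus X$, then $X\cup(X_v\cap X')$ and its union with $\{v\}$ are tight sets between $X$ and $X'$. A maximal chain of tight sets therefore grows one vertex at a time. This defines the order.

The rows of $A[Q,W\cup R]$ are independent, because a dependent row could be removed from $Q$ without changing any relevant rank. As $\emptyset$ is tight, $|Q|=k$. Similarly $|R|=k$.

Take $P$ from Lemma~\ref{lem:link}. It contains $W$, since a vertex of $W\setminus P$ could be removed from the linkage. In $A_1$, the cut just after $v$ has rank $k$ and contains the nonsingular submatrix $A_1[Q,R]$. This gives~\eqref{eq:letter}.
\end{proof}

The \emph{letter} of $v\in W$ is $u_v=A_1[Z,v]$. There are at most $q^{2k}$ letters, and the right side of~\eqref{eq:letter} is a sesquilinear function $B(u_v,u_{v'})$. Two letters $u,u'$ are \emph{orthogonal} if $B(u,u')=B(u',u)^*$. In that case, the entry between two vertices with these letters does not depend on their order. Otherwise it does.

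\begin{lemma}\label{lem:letters}
In this setting the following hold.
\begin{enumerate}
\item[(a)] If the vertices of $D\subseteq W$ have at most $c$ letters, then $\kappa_A(Q,R;W\setminus D)\ge k-c$.
\item[(b)] For every $v\in W$ we have $A_1(v,v)=B(u_v,u_v)$. In particular, each letter that occurs is orthogonal to itself.
\item[(c)] Between any two vertices with the same letter $u$ lies a vertex whose letter is not orthogonal to $u$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $D\subseteq W$, let $\mathcal N$ consist of the vectors $(x,y)\in L(A_1[W\cup Z])$ with $x=0$ on $W\setminus D$ and $y=0$ on $D$. After undoing the pivot, these restrict to vectors of $L(A[(W\cup Z)\setminus D])$. On $\mathcal N$ we have $\beta_{Q\cup X}=\beta_Q$ for all $X\subseteq W\setminus D$. Suppose that the image of $\mathcal N$ under $(x,y)\mapsto(x_Q,y_Q)$ has codimension at most $c$ in $\F^{2k}$. Then $\beta_Q$ has rank at least $2k-2c$ on $\mathcal N$, and~\eqref{eq:rank} gives $\kappa_A(Q,R;W\setminus D)\ge k-c$.

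For (a), consider the vectors $x$ supported on $Z$. The map $x\mapsto(x_Q,y_Q)$ is a bijection on them, and the condition $y_D=0$ imposes at most $c$ equations.

If (b) fails, then $A_1[Q+v,R+v]$ is nonsingular. For $D=\{v\}$, every pair $(x_Q,y_Q)$ then extends to a vector of $\mathcal N$. So $v$ can be removed from the linkage, a contradiction.

If (c) fails, then by (b) the two vertices have equal columns in $A_1[P]$. But $A_1[P]=-\varepsilon A[P]^{-1}$ is nonsingular.
\end{proof}

\section{Constructing a grid from a pattern}\label{sec:patterns}

In this section $\Cc$ is a fixed grid-free class. We study matrices made of many identical blocks.

\begin{definition}
A \emph{pattern} consists of a finite set $\Lambda$ of \emph{layers}, a finite set $Z$ of \emph{hubs}, a self-adjoint matrix on $Z$, a $Z\times\Lambda$ matrix $E$, and $\Lambda\times\Lambda$ matrices $B,C$ with $C=C^*$. Put
\[
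\omega=B-B^*,\qquad N=C-B,\qquad\text{so that}\qquad N^*=N+\omega.
\]
We write $B(u,v)=u^\dagger Bv$, and similarly for the other matrices, and identify a layer $a$ with $e_a$. Vectors $u,v\in\F^\Lambda$ are \emph{orthogonal} if $\omega(u,v)=0$. A \emph{letter} is a vector orthogonal to itself.

A \emph{word} is a sequence of letters and \emph{blocks}. Its matrix has as vertices the hubs, one vertex for each letter in the word, and a copy of $\Lambda$ for each block. Each vertex other than a hub carries a vector: its letter or its layer. For vertices carrying $u$ and $v$, the entry is $C(u,v)$ if they are in the same block, and $B(u,v)$ if the first is in an earlier term of the word. A letter $v$ has diagonal entry $B(v,v)$. The column on $Z$ of a vertex carrying $v$ is $Ev$.
\end{definition}

A set $\Ss$ of letters is \emph{available} if $\Cc$ contains the matrices of all words made of blocks and letters from $\Ss$. The pattern is \emph{realized} if the empty set is available. A layer $a$ is \emph{singular} if $N(a,a)=0$. A singular layer is a letter, and it can be added to any available set, because a block can be reduced to one vertex.

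The \emph{graph of $\Ss$} joins non-orthogonal letters. We will show that its components are small, by excluding paths, cliques and stars. For the first two we ignore hubs and blocks. Call $(B,\Ss)$ a \emph{letter system} if $\Cc$ contains the matrices, without hubs, of all words over $\Ss$.

Suppose that we add a fixed prefix and suffix to every word, and contract a nonsingular set $P$ of their vertices. We obtain a letter system $(B',\Ss)$ in which $B'-B$ is self-adjoint and has rank at most $|P|$. In particular, $\omega$ does not change.

\begin{fact}\label{fact:clean}
Given a letter system and $e\in\Ss$, such a contraction with $|P|\le2$ achieves $B(e,v)=0$ for all $v\in\Ss$. Letters orthogonal to $e$ that already have this property keep it.
\end{fact}
\begin{proof}
If $B(e,e)\ne0$, contract a copy of $e$ placed first. If $B(e,e)=0$ and $B(e,v)\ne0$, contract a copy of $e$ placed first and a copy of $v$ placed last. A copy of $e$ in second position has the same row as the first, so its row becomes zero. The letters in the second assertion have zero entries on $P$, so their rows do not change.
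\end{proof}

\begin{lemma}\label{lem:path}
Induced paths in the graphs of letter systems have bounded length.
\end{lemma}
\begin{proof}
Let $\Ss=\{x_1,\dots,x_{2n-1}\}$ induce a path in this order. By Fact~\ref{fact:clean}, we can make $B(e,v)=0$ for every even-indexed letter $e$ and all $v\in\Ss$. The odd-indexed letters are pairwise orthogonal, so $B$ is self-adjoint on them. Place a column basis of this matrix last and contract it. By Fact~\ref{fact:basis}, $B$ now vanishes on pairs of odd letters, and the rows of the even letters are unchanged.

The only remaining values are $B(o,e)=\omega(o,e)$, with $o$ odd and $e$ even. Scale the letters so that $B(x_{2i-1},x_{2i})=-1$ and $B(x_{2i+1},x_{2i})=1$. Consider the word
\[
(x_1x_3\cdots x_{2n-1}\,x_2x_4\cdots x_{2n-2})^n.
\]
Its matrix is a fundamental matrix of the $n\times n$ grid with one extra vertex joined to the first column. The spanning tree consists of the $n$ rows, extended to the extra vertex. The copies of $x_{2i-1}$ are the edges of row $i$, and the copies of $x_{2i}$ are the edges between rows $i$ and $i+1$. By Fact~\ref{fact:minor}, $n$ is bounded.
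\end{proof}

\begin{lemma}\label{lem:clique}
Cliques in the graphs of letter systems have bounded size.
\end{lemma}
\begin{proof}
Take a very large clique $z_1,\dots,z_m$. By Ramsey's theorem, assume that $B(z_i,z_j)$ equals $\beta$, $\delta$ or $\beta'$ according as $i<j$, $i=j$ or $i>j$. Then $\delta=\delta^*$ and $\beta\ne(\beta')^*$.

We first arrange that $\beta\ne\beta'$. Suppose $\beta=\beta'$. Then $\beta\ne\beta^*$, so $\alpha=\delta-\beta^*$ and $\alpha^*=\delta-\beta$ are nonzero. Put $\mu=\alpha^*/\alpha$, and discard fewer than $q$ letters so that $\mu^m=1$. The word $z_1\cdots z_m$ has matrix $T+\beta^*\one\one^\dagger$, where $T$ is upper triangular with $\alpha$ on the diagonal and $\beta-\beta^*$ above it. Back substitution gives
\[
T^{-1}(i,j)=-(\beta-\beta^*)\alpha^{-2}\mu^{j-i-1}\ne0\quad(i<j),
\qquad
\one^\dagger T^{-1}\one=\frac{1-\mu^m}{\beta-\beta^*}=0.
\]
So the matrix of this word is nonsingular, and its inverse differs from $T^{-1}$ by a matrix of rank at most one. Use the word as a prefix and contract it. A later copy of $z_j$ has column $\beta\one+\alpha^*e_j$ on the prefix. Hence the new matrix $(B(z_i,z_j))$ differs from $\alpha^*I-\alpha\alpha^*T^{-1}$ by a matrix of rank at most four. Pass to many indices on which this difference is constant. As $T^{-1}$ is upper triangular, another application of Ramsey's theorem gives $\beta\ne\beta'$.

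Next, apply Fact~\ref{fact:clean} to the first letter, which we now call $z_0$. Pass to many other letters on which the change in $B$ is constant. This preserves $\beta-\beta'$. Now $B(z_0,z_i)=0$, while $B(z_i,z_0)$ is a nonzero constant.

For $0<i<j$, a \emph{chord} $ij$ is a vertex carrying $z_i-z_j$, with diagonal entry $d=2\delta-\beta-\beta^*$. Every sequence of chords can be obtained as follows. Replace each chord $ij$ by the three letters $z_iz_jz_0$, and process the triples from left to right. The current copy of $z_0$ has nonzero entries only with the two vertices before it, and these entries are equal. Contracting it together with $z_j$ turns $z_i$ into the chord, and changes nothing else.

Consider a chord $ij$ followed by a chord $kl$, with four distinct ends. Their entry is $\beta-\beta'$ if $i<k<j<l$, is $\beta'-\beta$ if $k<i<l<j$, and is zero if the chords do not cross.

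We can make the diagonal entry of any chord zero. Put $\gamma=(\beta-\beta')(\beta-\beta')^*\ne0$. If the crossings of $\ell$ chords form an induced path, their determinant $D_\ell$ satisfies
\[
D_{-1}=0,\qquad D_0=1,\qquad D_\ell=dD_{\ell-1}-\gamma D_{\ell-2}.
\]
This recurrence is invertible over a finite field, and so it is periodic. Thus $D_\ell=0\ne D_{\ell-1}$ for some $\ell\ge1$. Attach a pendant path of $\ell-1$ short chords at one end of the given chord, and contract it. The diagonal entry becomes $D_\ell/D_{\ell-1}=0$, and no other entry changes.

Finally, take consecutive intervals of indices $I_0,\dots,I_n$. For $s\in[n]$ and $t\in[m']$, take a chord $c_{s,t}$ from $I_{s-1}$ to $I_s$. Arrange the ends by increasing $t$ in the even intervals and by decreasing $t$ in the odd ones, and list the chords by increasing $s$. Chords with the same $s$ are nested, and chords whose values of $s$ differ by at least two are disjoint. For $t\ne t'$, the chords $c_{s,t}$ and $c_{s+1,t'}$ cross for exactly one of the two relative orders of $t$ and $t'$.

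After making the diagonal zero, we therefore obtain the matrices of all words of length at most $m'$ over an induced path of $n$ letters. For $m'=n^2$, this includes the words used in the proof of Lemma~\ref{lem:path}, together with their prefixes and suffixes, once $n$ is large. That proof bounds $n$, and hence it bounds $m$.
\end{proof}

The \emph{signature} of a letter $v$ is $(Ev,Bv,B^*v)$.

\begin{lemma}\label{lem:star}
In the graph of an available set, an induced star has a bounded number of leaves with linearly independent signatures.
\end{lemma}
\begin{proof}
Let $c$ be the center, and let $a_1,\dots,a_n$ be such leaves. Let $A$ be the matrix of the word consisting of a block, then $(ca_1\cdots a_n)^n$, then another block. The leaves are pairwise orthogonal. So the column of the $t$-th copy of $a_i$ has the form
\[
\xi_i+\omega(c,a_i)\eta_t,
\]
where $\xi_i$ depends only on $i$, and $\eta_t$ is the indicator of the first $t$ copies of $c$. On the hubs and the two blocks, $\xi_i$ is the signature of $a_i$ and $\eta_t$ is zero. Hence all the $\xi_i$ and $\eta_t$ are independent. After scaling, the set $X$ of copies of leaves can be identified with the edges of an oriented $K_{n,n}$, so that their columns have the same linear dependencies as the incidence vectors.

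Choose $P_0$ to extend a basis of these columns to a column basis of $A$. For every spanning tree $T\subseteq X$, the set $P=P_0\cup T$ is a column basis. By Fact~\ref{fact:basis}, $(A*P)[X]$ is, up to scaling, the fundamental matrix for $T$, except that its $T\times T$ block is a submatrix of $-\varepsilon A[P]^{-1}$. We choose $T$ so that the relevant part of this block vanishes.

For linear functionals $\varphi,\psi$ on the column space, written as row vectors of their values on $P$, put
\[
\langle\varphi,\psi\rangle=\varphi A[P]^{-1}\psi^\dagger.
\]
A change of column basis replaces $A[P]$ by $S^\dagger A[P]S$ and $\varphi$ by $\varphi S$, for some invertible $S$. So this form does not depend on $T$. For $U\subseteq V(K_{n,n})$, let $\varphi_U$ vanish on $P_0$ and agree on $X$ with the signed indicator of the cut of $U$. It is additive in $U$. The entry of $A[P]^{-1}$ at two edges of $T$ is the value of the form on their fundamental cuts.

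Partition $V(K_{n,n})$ into adjacent pairs $U_1,\dots,U_n$. By Ramsey's theorem, on many indices $\langle\varphi_{U_i},\varphi_{U_j}\rangle$ depends only on whether $i<j$, $i=j$ or $i>j$. Merge these pairs into groups of $2p$ consecutive ones. Merge all remaining pairs, of which we keep at least one, into a last group. Since $p$ divides $2p$ and $\binom{2p}{2}$, the form vanishes on the span of the cuts of the groups other than the last.

The groups are the branch sets of a large clique minor. Choose $T$ to induce a tree in each group, and keep only one edge between each two groups, including the edges of $T$ between groups. The corresponding submatrix of $A*P$ is a fundamental matrix of the clique. By Fact~\ref{fact:minor}, $n$ is bounded.
\end{proof}

The next lemma produces new letters. It uses the finiteness of $\F$ to cancel the effect of a contraction by repeating it.

\begin{lemma}\label{lem:cancel}
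Let $\Ss$ be available, and let $\Gamma\subseteq\Lambda$ with $N[\Gamma]$ nonsingular. Then $\Ss\cup\{y\}$ is available in each of the following cases.
\begin{enumerate}
\item[(a)] The vector $y$ is supported on $\Gamma+a$ for some layer $a\notin\Gamma$, with $y_a=1$ and $Ny=0$ on $\Gamma+a$.
\item[(b)] We have $y=x+h$, where $x\in\Ss$, the vector $h$ is supported on $\Gamma$, and $Nh=\omega x$ on $\Gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
We show how to insert one copy of $y$ anywhere in a word without changing the other entries. Insert $e=(q^{|\Gamma|})!$ consecutive blocks restricted to $\Gamma$, and let $T$ be their vertex set. Add one more vertex $z$. In (a), it is the vertex $a$ of the last block. In (b), it is the letter $x$, placed just before the last block.

Let $U\colon\F^{T+z}\to\F^\Lambda$ send each vertex to the vector it carries, and write
\[
A[T+z]=K+U^\dagger BU.
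\]
The matrix $K$ is block lower triangular. It agrees with $N$ inside blocks and with $-\omega$ below them, and $K(z,z)=0$ in case (b). In both cases there is a vector $Y$ with
\[
Y_z=1,\qquad KY=0,\qquad UY=y.
\]
Indeed, in (a) put $y$ on the last block, and in (b) put $1$ on $z$ and $h$ on the last block.

Let $K_0=K[T]$, which is nonsingular, and let $U_0$ be the restriction of $U$ to $T$. We claim that $U_0K_0^{-1}U_0^\dagger=0$. Suppose that $K_0X$ has the same value $b\in\F^\Gamma$ on every block. The sums $s_i$ of the first $i$ blocks of $X$ satisfy
\[
s_0=0,\qquad s_{i+1}=s_i+N[\Gamma]^{-1}\bigl(b+\omega[\Gamma]s_i\bigr).
\]
The linear part of this affine map is $N[\Gamma]^{-1}N[\Gamma]^*$, so the map permutes $\F^\Gamma$. Hence $s_e=0$, which proves the claim.

It follows that $A[T]$ has inverse $K_0^{-1}-K_0^{-1}U_0^\dagger BU_0K_0^{-1}$, and that $U_0A[T]^{-1}U_0^\dagger=0$. Every vertex outside $T+z$ has a column on $T+z$ that lies in the image of $U^\dagger$. So contracting $T$ changes no entry between such vertices.

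Let $X=Y+X_0$, where $X_0=-A[T]^{-1}U_0^\dagger By$ is supported on $T$. Then $X_z=1$, $AX=0$ on $T$, and $UX=y$. Thus, after the contraction, $z$ has the entries of $y$ with all other vertices. Its diagonal entry is
\[
X^\dagger AX=Y^\dagger AY+Y^\dagger AX_0=B(y,y),
\]
because $AY=U^\dagger By$ on $T+z$ and $UX_0=0$. In particular, $y$ is a letter.
\end{proof}

Call distinct layers $a,b$ \emph{adjacent} if $N(a,b)\ne0$ or $\omega(a,b)\ne0$. This is symmetric, and it says that the two layers are coupled in a word made of blocks. A pattern is \emph{connected} if this graph is connected. A singular layer is \emph{anchored} if it is not orthogonal to some singular layer.

\begin{lemma}\label{lem:pattern}
There is $r$ such that in every realized connected pattern, the anchored singular layers $a$ have at most $r$ different columns $Ea$.
\end{lemma}
\begin{proof}
Let $\Ss$ be a maximal available set. It contains all singular layers. We claim that the graph of $\Ss$ has a single component containing all the anchored ones.

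Suppose not. Then there are letters $x,x'$ in different components, neither of them isolated, and a walk of adjacent layers $a_1,\dots,a_\ell$ with $\omega(x,a_1)\ne0$ and $\omega(a_\ell,x')\ne0$. Indeed, join two anchored layers from different components by a walk, and let $x,x'$ be their anchors. Choose all these so that $\ell$ is minimum. The walk is then an induced path, $a_2,\dots,a_\ell$ are orthogonal to the whole component of $x$, and $a_1,\dots,a_{\ell-1}$ are orthogonal to $x'$.

Write $a_{\ell+1}=x'$. Let $j$ be the first index with $\omega(a_j,a_{j+1})\ne0$, and put $\Gamma=\{a_1,\dots,a_j\}$. Then $N[\Gamma]$ is a path matrix. Among $x,a_1,\dots,a_j$, only $a_j$ is non-orthogonal to $a_{j+1}$. We find $y\in\Ss$ in the component of $x$ with $\omega(y,a_{j+1})\ne0$. This shortens the walk, or joins the two components if $j=\ell$, and so gives a contradiction.

If $N[\Gamma]$ is singular, let $y$ be its kernel vector with $y_{a_1}=1$. Fact~\ref{fact:path} and Lemma~\ref{lem:cancel}(a), applied to $\Gamma-a_1$, give $y\in\Ss$. The first and last coordinates of $y$ are nonzero, so $y$ is orthogonal to neither $x$ nor $a_{j+1}$.

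If $N[\Gamma]$ is nonsingular, put $h=\omega(a_1,x)N[\Gamma]^{-1}e_{a_1}$ and $y=x+h$. Lemma~\ref{lem:cancel}(b) gives $y\in\Ss$. Since $h_{a_j}\ne0$, we have $\omega(y,a_{j+1})\ne0$. If $h_{a_1}\ne0$, then $\omega(x,y)\ne0$. Otherwise $\omega(w,y)=\omega(w,x)\ne0$ for any neighbor $w\in\Ss$ of $x$. This proves the claim.

Letters with equal signatures have equal neighborhoods. So one letter of each signature in this component induces a connected graph. A sufficiently large connected graph contains a long induced path, a large clique, or a large induced star. In the last case, many leaves have independent signatures, since $\F$ is finite. Lemmas~\ref{lem:path}, \ref{lem:clique} and~\ref{lem:star} bound the number of signatures, and hence the number of columns $Ea$.
\end{proof}

\section{Preserving a linkage: proofs of Theorems~\ref{thm:family} and~\ref{thm:twins}}

We begin with a weak form of a lemma of Ding, Oporowski, Oxley and Vertigan~\cite{DOOV}.

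\begin{lemma}\label{lem:couple}
\begin{enumerate}
\item[(a)] The matrix between two coupled sequences of length more than $q^{2c}$ has rank more than $c$.
\item[(b)] If $X\cap Y=\emptyset$ and $A[X,Y]$ has more than $q^m$ distinct columns, then some sequence of length $m$ in $X$ is coupled with a sequence in $Y$.
\end{enumerate}
\end{lemma}
\begin{proof}
If (a) fails, then two indices have equal rows and equal columns, and give a constant $2\times2$ submatrix.

For (b), keep only distinct columns. Choose a row $x_1$ that is not constant on them. Keep the columns on which it takes its most frequent value, and let $y_1$ be one of the other columns. Repeat. For $i<j$, the vertex $x_i$ distinguishes $y_i$ and $y_j$.
\end{proof}

In the next two lemmas, $(Q,R,W)$ is a minimal $k$-linkage of $A$, and we use the notation of Section~\ref{sec:linkage}. The pivot from $A$ to $A_1$ can destroy a coupling. We show that it leaves a bounded chain of couplings in its place.

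\begin{lemma}\label{lem:transfer}
For all $k,m$ there is $M$ with the following property. If $(x_j)_{j\in[M]}$ and $(y_j)_{j\in[M]}$ are coupled in $A$, then there is a family of $m$ tuples of length at most $2q^{2k}+2$ that is connected in $A_1$, whose first layer consists of vertices $x_j$ and whose last layer consists of vertices $y_j$.
\end{lemma}
\begin{proof}
Pass to a subsequence so that each of $\Xx=\{x_j\}$ and $\Yy=\{y_j\}$ is either contained in $W$ or disjoint from $W\cup Z$. Delete all vertices outside $W\cup Z\cup\Xx\cup\Yy$. By Lemma~\ref{lem:couple}(b), we may assume that $\rk A_1[\Xx,\Yy]$ is bounded in terms of $m$.

Define the \emph{$\Xx$-trace} of $v\in W$ as follows. If $\Xx\subseteq W$, it is the indicator vector of $\{v\}\cap\Xx$. Otherwise it is $A_1[\Xx,v]$. Define $\Yy$-traces in the same way. For an interval $I$ of $W$, let $G_I$ be the graph on $I$ in which two vertices are adjacent when their letters are not orthogonal.

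We greedily choose consecutive intervals $I_1,I_2,\dots$, starting at the beginning of $W$, and vertices $v_i,v_i'\in I_i$. At step $i$, call a vertex \emph{$\Xx$-new} if its $\Xx$-trace is nonzero and differs from those of $v_1,\dots,v_{i-1}$. Define \emph{$\Yy$-new} using $v'_1,\dots,v'_{i-1}$. Let $I_i$ be the shortest next interval such that some component of $G_{I_i}$ contains an $\Xx$-new vertex $v_i$ and a $\Yy$-new vertex $v'_i$.

Suppose first that the process makes sufficiently many steps, in terms of $k$ and $m$. Join $v_i$ to $v_i'$ by a shortest path in $G_{I_i}$. Such a path uses each letter at most twice, so many of the paths have the same sequence of letters. Their consecutive layers are coupled in $A_1$, because the intervals are disjoint and consecutive letters are not orthogonal. If $\Xx\subseteq W$, then the $v_i$ belong to $\Xx$. Otherwise they have distinct columns on $\Xx$, and Lemma~\ref{lem:couple}(b) couples many of them with vertices of $\Xx$. Doing the same at the other end gives the required family.

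Suppose instead that the process stops after $t$ steps, where $t$ is bounded in terms of $k$ and $m$. Remove the last vertex of each $I_i$. What remains of $W$ consists of at most $t+1$ intervals, including the final part of $W$. In none of these intervals $I$ does a component of $G_I$ contain both an $\Xx$-new and a $\Yy$-new vertex, where ``new'' refers to the end of the process. Let $X$ be the union of $\Xx\setminus W$ and the components that contain an $\Xx$-new vertex.

The cut-rank of $X$ in $A_1$ is bounded in terms of $k$ and $m$, for the following reasons.
\begin{itemize}
\item Vertices of $X\cap W$ in the same interval and with the same letter have equal rows on $W\setminus X$.
\item Apart from the $t$ removed vertices, $W\setminus X$ has at most $t+1$ different $\Xx$-traces.
\item The set $X\cap W$ has at most $t+1$ different $\Yy$-traces.
\item We have $|Z|=2k$, and $A_1[\Xx,\Yy]$ has bounded rank.
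\end{itemize}
On the other hand, for all but at most $3t$ indices $j$ we have $x_j\in X$ and $y_j\notin X$. Cut-rank is the same in $A$ and $A_1$, so Lemma~\ref{lem:couple}(a) bounds $M$.
\end{proof}

\begin{lemma}\label{lem:few}
Let $\Cc$ be grid-free, and let $r$ be as in Lemma~\ref{lem:pattern}. For all $k,\ell$ there is $M$ with the following property. If $A\in\Cc$ has a connected family of $M$ tuples of length $\ell$, then there are at most $r$ letters $u$ such that some layer of the family consists entirely of vertices of $W$ with letter $u$.
\end{lemma}
\begin{proof}
Suppose that, for fixed $k$ and $\ell$, there are counterexamples with $M$ arbitrarily large. In such a counterexample, choose a walk through coupled layers that visits every layer and has length at most $2\ell$. Apply Lemma~\ref{lem:transfer} to its first step. The last layer of the resulting family consists of vertices from the second layer of the walk. In $A$, these are coupled with the vertices of the third layer in their own original tuples. Apply Lemma~\ref{lem:transfer} again, and append the result to the tuples that survive.

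Continuing along the walk gives a long family that is connected in $A_1$. The length of its tuples is bounded in terms of $k$ and $\ell$. For each original layer, it has a layer made of vertices from that one.

In particular, it has $r+1$ layers in $W$ with constant and distinct letters. For each of these layers, list its vertices in the order of $W$ and keep every second one. By Lemma~\ref{lem:letters}(c), after each kept vertex and before the next vertex of the layer there is a vertex with a non-orthogonal letter. Add it to the tuple, and pass to a subfamily in which the added vertices have a constant letter. The new layer is coupled with the old one.

Discard the tuples that meet $Z$. By Ramsey's theorem, pass to a long subfamily in which entries and equalities depend only on the layers and on the order of the tuples, and entries with $Z$ depend only on the layers. Each layer is injective, so different tuples are now disjoint. Merge identical layers. We obtain the matrix of a long word of blocks for a connected pattern with hubs $Z$.

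By Lemma~\ref{lem:letters}(b), the $r+1$ chosen layers and the added layers are singular. Each chosen layer is anchored by its added layer, and the chosen layers have distinct columns on $Z$. There are only finitely many possible patterns, so one of them occurs with arbitrarily many blocks and is realized. This contradicts Lemma~\ref{lem:pattern}.
\end{proof}

Both theorems now follow, with the same $r$.

\begin{proof}[Proof of Theorem~\ref{thm:family}]
Choose a minimal $k$-linkage inside $(Q,R,Y)$, with middle set $W$. Pass to a long subfamily in which each layer either avoids $W$ or lies in $W$ and has a constant letter. By Lemma~\ref{lem:few}, for each remaining tuple $O_t$ the set $O_t\cap W$ has at most $r$ letters. Apply Lemma~\ref{lem:letters}(a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:twins}]
Choose a minimal $k$-linkage inside $(Q,R,Y)$, with sets $W$ and $Z$ as before. Pass to a subsequence whose terms have equal columns on $Z$. Color a pair $i<j$ by the set of letters of the vertices of $W$ that distinguish $s_i$ and $s_j$ in $A$. By Ramsey's theorem, there is a long subsequence with a constant color $\mathcal A$.

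For each $u\in\mathcal A$, the terms have pairwise distinct columns on the vertices with letter $u$. Apply Lemma~\ref{lem:couple}(b) for each $u$ in turn. If $\mathcal A\neq\emptyset$, we obtain a long connected family in $A$, with one layer of terms $s_j$ and one layer for each $u\in\mathcal A$. By Lemma~\ref{lem:few}, $|\mathcal A|\le r$.

The set $D$ of this subsequence avoids $Z$, and every vertex of $D\cap W$ has its letter in $\mathcal A$. Apply Lemma~\ref{lem:letters}(a).
\end{proof}

\section{Constructing a crossing: proof of Theorem~\ref{thm:main}}

We first find many vertices with very different columns. The initial step of the proof is the near-twin decomposition of Gajarsk\'y et al.~\cite{GHOLR}.

\begin{lemma}\label{lem:far}
For all $M,d$ and all sufficiently large $\theta$, every $\theta$-connected matrix $A$ has a pivot $A*P$, possibly with $P=\emptyset$, in which some $M$ columns differ pairwise in at least $d$ positions.
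\end{lemma}
\begin{proof}
Suppose that $A$ itself has no such columns; equivalently, it has no such rows. Choose a maximal set of rows that differ pairwise in at least $d$ positions, and call them centers. Assign to each vertex a center from which its row differs in fewer than $d$ positions. Partition $V$ into at most $c=Mq^M$ cells, according to the assigned center and the entries in the center rows. For cells $I,J$, the center assigned to $I$ has a constant entry $\alpha_{IJ}$ on $J$.

Let $V_0$ be the union of the cells with more than $2d$ vertices. For two such cells we have $\alpha_{IJ}=\alpha_{JI}^*$, since otherwise counting the exceptional entries gives $|I||J|<d(|I|+|J|)$. Thus $A[V_0]=N+E$, where $E$ is self-adjoint of rank at most $c$, and $N$ has fewer than $d$ nonzero entries in each row.

Consider the graph of the nonzero off-diagonal entries of $N$. Every union of its components has cut-rank at most $c+2cd$ in $A$. When $\theta$ is large, some component must therefore be large. Its degree is bounded, so it contains a long induced path $T$.

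The matrix $N[T]$ has nullity at most one, so $A[T]$ has nullity at most $c+1$. Let $P$ be a column basis of $A[T]$. It contains a long subpath $T'$, whose vertices we number consecutively. Choose $M$ vertices $i\in T'$, at distance more than $2d+2$ from each other and from the ends of $T'$, for which the vectors $E[P]A[P]^{-1}e_i$ are all equal.

For two of them $i<j$, the vector $x=A[P]^{-1}(e_i-e_j)$ satisfies $N[P]x=e_i-e_j$. If $x$ has no two consecutive zeros between $i$ and $j$, then it has at least $d$ nonzero entries. Otherwise the three-term recurrence gives $x_i=x_{i+1}=0$, and then $x_{i-1}\ne0$. The same recurrence shows that $x$ has no two consecutive zeros in $T'$ before $i$, so again it has at least $d$ nonzero entries. Hence the chosen columns of $A*P$ are as required.
\end{proof}

From now on, suppose for a contradiction that $\Cc$ is grid-free and has unbounded rank-width. Let $r$ be as in Theorems~\ref{thm:family} and~\ref{thm:twins}.

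We work with a set $X$ of vertices that contains $2n$ disjoint pairs $\{h_c,h_c'\}$, for $c\in[2n]$, called \emph{terminals}. The first $n$ are \emph{row terminals} and the others are \emph{column terminals}. Let $W_c$ be the set of vertices outside $X$ that distinguish terminal $c$ and no other terminal. Let $Y$ be the set of vertices outside $X$ that distinguish no terminal.

\begin{lemma}\label{lem:terminals}
For all $n,K$, some $A\in\Cc$ has terminals such that, whenever $a\le n<b$, either some vertex outside $X$ distinguishes exactly the terminals $a$ and $b$, or $\kappa_A(W_a,W_b;Y)\ge K$.
\end{lemma}
\begin{proof}
Choose $M$ large in terms of $n$ and $K$, and put $d=M+g(K+3r+M)+1$. By Lemma~\ref{lem:far}, take a $\theta$-connected $A\in\Cc$ with $\theta>d$, and an ordered set $X$ of $M$ vertices whose columns differ pairwise in at least $d$ positions. Every $4n$-subset of $X$ defines terminals, by pairing consecutive elements.

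Suppose that each such subset fails for some $(a,b)$. By Ramsey's theorem, the same $(a,b)$ fails for all $4n$-subsets of a large set $X'\subseteq X$. Fix terminals $a$ and $b$ as two pairs of consecutive elements of $X'$ that leave three long intervals of $X'$. Let $D_a$ and $D_b$ be the sets of vertices outside $X$ that distinguish them. Each has at least $d-M$ elements.

If there is $v\in D_a\cap D_b$, choose the other terminals from the three intervals so that $v$ distinguishes none of them. This contradicts the failure of $(a,b)$.

Otherwise, $\theta$-connectivity gives
\[
\kappa_A\bigl(D_a,D_b;V\setminus(X\cup D_a\cup D_b)\bigr)\ge K+3r,
\]
because deleting $X$ decreases a cut-rank by at most $M$. Apply Theorem~\ref{thm:twins} to the three intervals in turn, with $m=4n$, and choose the other terminals from the resulting subsequences. Then $\kappa_A(W_a,W_b;Y)\ge K$, again a contradiction.
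\end{proof}

We now replace these connectivities by short connections that exist simultaneously. Order the pairs $(a,b)$ with $a\le n<b$ lexicographically.

\begin{lemma}\label{lem:seal}
For every $n$, some $A\in\Cc$ has terminals and vertices $y_{ab}\notin X$, for $a\le n<b$, such that for each $c\in\{a,b\}$ one of the following holds.
\begin{enumerate}
\item[(i)] The vertex $y_{ab}$ distinguishes terminal $c$, and no other terminal of the same kind (row or column).
\item[(ii)] The vertex $y_{ab}$ distinguishes no terminal of that kind, but it distinguishes two vertices of $W_c$ that are not distinguished by any earlier $y_{a'b'}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $k_1\gg k_2\gg\dots\gg k_{n^2+1}=1$, and apply Lemma~\ref{lem:terminals} with $K=k_1$. The pairs $(a,b)$ that satisfy its first alternative already have a suitable vertex. We treat the other pairs in order, pivoting only inside $Y$ and shrinking $Y$ as we go. We maintain the following invariants.
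\begin{itemize}
\item No vertex of $Y$ distinguishes a terminal, or a pair already chosen for (ii).
\item Before step $i$, every pair $(a,b)$ still to be treated has $\kappa(W_a,W_b;Y)\ge k_i$.
\end{itemize}
Pivots inside $Y$ preserve these connectivities. By Fact~\ref{fact:seal}, they also preserve the sets $W_c$ and all instances of (i) and (ii) already established.

Consider step $i$, with pair $(a,b)$. Take $P$ from Lemma~\ref{lem:link} for $(W_a,W_b,Y)$. Pivot on a column basis $P_0$ of $A[P\cap Y]$, and put $Y'=(P\cap Y)\setminus P_0$. In the new matrix,
\[
A[Y']=0\qquad\text{and}\qquad\kappa_A(W_a,W_b;Y')\ge k_i,
\]
since the remaining pivot on $P\setminus P_0$ takes place inside $W_a\cup W_b\cup Y'$.

Greedily choose $z_1,z_2,\ldots\in Y'\cup W_b$ as follows. The vertex $z_j$ must distinguish some $s_j,s_j'\in W_a$ that no earlier $z$ distinguishes. If $z_j\in Y'$, it must also distinguish some $t_j,t_j'\in W_b$ that no earlier $z$ distinguishes.

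Suppose that the process stops after $m$ steps. The entries with $z_1,\dots,z_m$ split each of $W_a$ and $W_b$ into at most $q^m$ classes. Every vertex of $W_b$ is constant on the classes of $W_a$. Let $Y_b$ be the set of vertices of $Y'$ that are also constant on these classes. The vertices of $Y_a=Y'\setminus Y_b$ are then constant on the classes of $W_b$. Therefore
\[
k_i\le\rk A[W_a\cup Y_a,\ W_b\cup Y_b]\le2q^m.
\]
So $m$ is as large as we wish. Keep half of the indices, so that either all $z_j$ are in $Y'$ or all are in $W_b$. In the second case, ignore the sequences $(t_j)$ and $(t'_j)$ below.

Pass to indices on which each of the four sequences $(s_j),(s_j'),(t_j),(t_j')$ has constant entries with all the earlier vertices $y_{a'b'}$. For each pair still to be treated after this step, apply Theorem~\ref{thm:twins} to the four sequences in turn, starting with $k=k_{i+1}+4r$. Each application shrinks the common index set. If $k_i$ is large enough, two indices $j<l$ survive.

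Remove from $Y$ all vertices that distinguish one of
\[
\{s_j,s_l\},\qquad\{s'_j,s'_l\},\qquad\{t_j,t_l\},\qquad\{t'_j,t'_l\}.
\]
Every pair still to be treated retains connectivity at least $k_{i+1}$.

Put $y_{ab}=z_j$. It distinguishes $s_j$ and $s_j'$, but not $s_l$ and $s_l'$. So it distinguishes $\{s_j,s_l\}$ or $\{s'_j,s'_l\}$, which gives (ii) for $c=a$. For $c=b$, we get (ii) in the same way if $z_j\in Y'$, and (i) if $z_j\in W_b$.
\end{proof}

It remains to show that this configuration cannot occur in $\Cc$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If the theorem fails for $A_0$, then the matrices with no pivot-minor $A_0$ form a class $\Cc$ as above. Apply Lemma~\ref{lem:seal} with $n$ very large. To each cell $(a,b)$, associate the tuple consisting of $y_{ab}$, the vertices of its two terminals, and the pairs used in (ii).

Write $(a,b)\prec(a',b')$ if $a<a'$ and $b<b'$. By the product Ramsey theorem, we can pass to a large set of rows and a large set of columns such that:
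\begin{itemize}
\item all cells satisfy the same alternatives (i) or (ii), and their tuples induce the same matrix; and
\item the matrix between two tuples is the same for all pairs $(a,b)\prec(a',b')$.
\end{itemize}

Consider a $\prec$-increasing sequence of cells. Suppose that a vertex distinguishes a pair in its own tuple, but not the corresponding pair in a later tuple. Then its layer is coupled with one of the two layers of that pair. Indeed, if both $2\times2$ submatrices were constant, the vertex would distinguish both pairs or neither. The required distinctness of the vertices follows from (i), (ii) and the definition of the sets $W_c$.

Apply this to $y_{ab}$ and, in case (ii), also to the vertex of $W_c$ with which it is coupled. We obtain vertices $H_a\in\{h_a,h_a'\}$ and $G_b\in\{h_b,h_b'\}$, and sequences $\pi(a,b)$ of at most five vertices, leading from $H_a$ to $G_b$. The positions used are the same for all cells. They have the following two properties.
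\begin{enumerate}
\item[(P1)] Along every $\prec$-increasing sequence of cells, consecutive layers of the sequences $\pi(a,b)$ are coupled.
\item[(P2)] For $(a,b)\prec(a',b')$, the entry between a vertex of $\pi(a,b)$ and a vertex of $\pi(a',b')$ depends only on their positions.
\end{enumerate}

Put $k=r+6$ and $\nu=16q^{2k}+1$. Let $M$ be given by Theorem~\ref{thm:family} for this $k$ and for tuples of length at most $15\nu$. Since $n$ is very large, we can index some rows by pairs $(t,w)$ with $0\le t\le M+1$ and $w\in[\nu]$, and some columns by pairs $(t,w)$ with $0\le t\le M+1$ and $0\le w\le\nu$, both in lexicographic order. For $w\in[\nu]$, keep the sequences
\[
\pi\bigl((t,w),(t,w)\bigr),\qquad
\pi\bigl((t,w),(t-1,w)\bigr),\qquad
\pi\bigl((t,w),(t,0)\bigr),
\]
whenever they are defined. Put $Q=\{H_{(0,w)}:w\in[\nu]\}$ and $R=\{H_{(M+1,w)}:w\in[\nu]\}$. Let $Y$ now denote the set of all other vertices of these sequences.

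For each $w$, the sequences of the first two types form a walk from $Q$ to $R$. Any cut between $Q$ and $R$ separates two consecutive vertices of each of these $\nu$ walks. For more than $q^{2k}$ values of $w$, this happens in the same type of sequence, at the same position and in the same direction. The corresponding cells form a $\prec$-increasing sequence. By (P1) and Lemma~\ref{lem:couple}(a),
\[
\kappa_A(Q,R;Y)\ge k.
\]

For $t\in[M]$, let $O_t$ list the vertices of all kept sequences whose row has first coordinate $t$, with shared ends listed once. These sequences are joined through the vertices $H_{(t,w)}$ and $G_{(t,0)}$. By (P1), $O_1,\dots,O_M$ is a connected family. Theorem~\ref{thm:family} gives $t$ with
\[
\kappa_A(Q,R;Y\setminus O_t)\ge k-r=6.
\]
However, every cell used in a row before step $t$ precedes, in the order $\prec$, every cell used in a row after step $t$. Put the remaining vertices of the earlier sequences on the side of $Q$, and all other remaining vertices on the side of $R$. By (P2), this cut has at most five distinct rows, so its rank is at most five. This contradiction completes the proof.
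\end{proof}

\end{document}
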